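\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{linlemma}{Lemma A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp edge]{Two Dimensional Incompressible Ideal Flow Past a Sharp Edge}
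\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two dimensional incompressible Euler equations outside a half-line, or outside a wedge of angle less than $\pi/4$, when the fluid is driven around the edge with an amplitude $t^m$. We construct a self-similar weak solution whose vorticity is a nonnegative measure and which satisfies the Kutta condition at every positive time. This solves the existence part of Prandtl's starting vortex problem for such edges, in the class of weak solutions. As in [Lacave, Two Dimensional Incompressible Ideal Flow Around a Small Curve], the Biot-Savart law is written with a conformal mapping and corrected by a harmonic field. The new point is a sign property of the corrected kernel, which prevents the vorticity from collapsing onto the edge.
\end{abstract}

\maketitle

\section{Introduction}

This work is concerned with the way an ideal fluid turns around a sharp edge. The flow outside a curve was constructed by Lacave in \cite{lac_thin}. In \cite{lac_small} he determined its limit when the curve shrinks to a point, extending a result of Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL} on smooth obstacles. In these flows the vorticity is only transported, and the velocity is in general unbounded at the end-points. Aerodynamics rejects such a behavior. It imposes the \emph{Kutta condition}, which asks that the singular term of the velocity vanish, and it allows vorticity to be created for this purpose. We ask whether the Euler equations have unsteady solutions which follow this rule.

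We study the model case, which goes back to Prandtl \cite{prandtl}. Identifying $\R^2$ with $\C$, we fix $1<\alpha\le 2$ and we set
\[ \Pi:=\{re^{i\theta}:\ r>0,\ 0<\theta<\alpha\pi\},\qquad T(z):=z^{1/\alpha},\qquad H:=\na^\perp \im T, \]
where $\na^\perp=(-\pd_2,\pd_1)$. The domain $\Pi$ is the exterior of a wedge of angle $(2-\alpha)\pi$, which is a half-line if $\alpha=2$. The field $H$ is the potential flow around the edge, and $|H(x)|=\alpha^{-1}|x|^{1/\alpha-1}$ blows up at the origin. We denote by $L^2_\sigma(\Pi)$ the closure in $L^2$ of $\{\na^\perp\phi:\phi\in C_c^\infty(\Pi)\}$. Its elements are divergence free and tangent to the boundary.

\begin{definition}\label{def}
Let $U$ be a continuous function on $(0,\infty)$. We call $u$ a weak solution of the Euler equations driven by $U$ if
\[ u-UH\in L^\infty_{\loc}([0,\infty);L^2_\sigma(\Pi)),\qquad \lim_{t\to0}\|u(t)-U(t)H\|_{L^2(\Pi)}=0, \]
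and if, for every $\phi\in C^\infty_c((0,\infty)\times\Pi)$,
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\Pi \bigl(u\cdot\pd_t\na^\perp\phi+u\otimes u:\na\na^\perp\phi\bigr)\,dx\,dt=0 .
\end{equation}
\end{definition}

The potential flow $U(t)H$ is always such a solution. If the vorticity $\omega=\curl u$ vanishes near the edge, the Biot-Savart law shows that $u$ is bounded there exactly when
\begin{equation}\label{kutta}
\frac1\pi\int_\Pi \frac{\im T(x)}{|T(x)|^2}\,\omega(t,dx)=U(t).
\end{equation}
This identity makes sense for any nonnegative measure. It is the form of the Kutta condition used in the theory of vortex shedding \cite{rott,pullin}.

When $U(t)=t^m$ there is no length scale, and the \emph{starting vortex problem} consists in finding a self-similar solution which satisfies \eqref{kutta}. The case $m=0$ describes an impulsive start. Approximate solutions were proposed by Anton \cite{anton} and Rott \cite{rott}. Pullin \cite{pullin} computed a solution in which the vorticity is a spiral sheet, and compared it with experiments in \cite{pullin_perry}. To our knowledge, no existence theorem is available, even in a weak class. Our goal is to prove the following result.

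\begin{theorem}\label{main}
Let $\frac74<\alpha\le2$ and $m>-\frac1{2\alpha}$, and set $\beta:=\frac{\alpha(1+m)}{2\alpha-1}$. There exists a weak solution driven by $U(t)=t^m$, of the form
\[ u(t,x)=t^{\beta-1}V(x/t^\beta), \]
with the following properties for every $t>0$.
\begin{itemize}
\item[(a)] The vorticity $\omega(t)$ is a nonnegative Radon measure on $\Pi$, without atoms, and $0<\int_\Pi\dist(x,\pd\Pi)\,\omega(t,dx)<\infty$.
\item[(b)] The Kutta condition \eqref{kutta} holds. Moreover, there exist $\kappa=\kappa(\alpha)>0$ and $C=C(\alpha,m)$ such that
\[ \frac1{r^2}\int_{\Pi\cap B(0,r)}|u(t,x)|\,dx\le C\,t^m\,r^{\frac1\alpha-1}\Bigl(\frac r{t^\beta}\Bigr)^{\kappa}\qquad\text{for all }r>0 . \]
\item[(c)] The quantity $I(t):=\int_\Pi\im T\,d\omega(t)$ is finite, and we have the energy inequality
\[ \frac12\frac{d}{dt}\|u(t)-U(t)H\|^2_{L^2(\Pi)}\le U(t)I'(t). \]
\end{itemize}
\end{theorem}

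The estimate in (b) improves on the singularity of the potential flow by a power of $r$. In (c), equality is the usual energy balance of smooth flows. The condition on $m$ means that $\beta>1/2$. It is the natural one, since circulations scale like $t^{2\beta-1}$ and should vanish at the initial time. For $m=0$, the theorem gives a second solution issuing from the irrotational datum $H$, and delaying it in time gives infinitely many.

Theorem \ref{main} concerns weak solutions, and it leaves the finer description of \cite{pullin} open. We do not prove that the vorticity is carried by a curve attached to the edge, that the velocity is bounded there, or that the profile is unique. By (a) and (b), the vorticity has finite mass in every sector which stays away from the two sides, but we do not bound its mass along the sides. The restriction $\alpha>7/4$ comes from Lemma \ref{exact}, and we have no reason to think that it is optimal.

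\bigskip

Let us compare with earlier existence results. In singular domains, the solutions of \cite{lac_thin,GVL} carry only the vorticity which is present initially. The same is true of the vortex sheets of one sign constructed by Delort \cite{delort} and, up to a flat wall, by Lopes Filho, Nussenzveig Lopes and Xin \cite{LLX}. Self-similar solutions are known in the whole plane: logarithmic spirals \cite{CKO}, algebraic spirals under symmetry assumptions \cite{elling,SWZ}, and solutions from large data \cite{choi}. None of them involves a solid edge. Flows which separate from an edge have been constructed in the steady case, see \cite{ACF} and, more recently, \cite{CYZ}.

We start from the method of \cite{lac_small,ILL}. There the Biot-Savart law is made explicit by a conformal mapping, and a multiple of the harmonic field is included in the kernel in order to obtain estimates which survive a dilation. In these articles the multiple cancels the circulation around the obstacle. Here we choose it so as to cancel the singularity at the edge, and every velocity that we consider then satisfies the Kutta condition. We create vorticity in a small neighborhood of the edge, we add a small viscosity, and we find the profile by a fixed point theorem. This last idea is inspired by the work of Jia and \v Sver\'ak \cite{JS} on the Navier-Stokes equations. The nonlinear term is handled by the symmetrization of Delort \cite{delort} and Schochet \cite{schochet}.

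The difficulty is that the weight in \eqref{kutta} is unbounded. A vanishing amount of vorticity, placed very close to the edge, can satisfy \eqref{kutta}, and the limit would then be the potential flow. We exclude this by finding a test function for which the symmetrized kernel is \emph{pointwise negative} (Proposition \ref{sign}). It is a deformation of the test function which gives the classical formula for the suction force at the edge of a plate.

The paper has three more sections. Section \ref{sect2} contains the Biot-Savart law and the study of its symmetrized kernel. In Section \ref{sect3} we construct the approximate profiles and we estimate them. We pass to the limit in Section \ref{sect4}. A linear problem is solved in the Annexe, which is followed by a list of notations.

\section{Conformal mapping}\label{sect2}

From now on $\alpha$ and $m$ are as in Theorem \ref{main}, and $\lambda:=2\beta-1>0$. Note that $m=\lambda-\beta/\alpha$. Unless a subscript indicates otherwise, the constants $C$ depend only on $\alpha$ and $m$.

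\subsection{Biot-Savart law}\

The map $T$ is a biholomorphism from $\Pi$ onto the upper half-plane $\HH$. We write
\[ \zeta=T(x)=\xi+i\eta=\rho e^{i\vt},\qquad s:=\rho^2,\qquad j:=\alpha^2\rho^{2\alpha-2}. \]
A function or a measure on $\Pi$ is identified with its image on $\HH$. Derivatives without subscript refer to $\zeta$. We have
\[ dx=j\,d\zeta,\quad x\cdot\na_x=\tfrac1\alpha\zeta\cdot\na,\quad \Delta_x=j^{-1}\Delta,\quad \na_x^\perp\psi\cdot\na_x\phi=j^{-1}\na^\perp\psi\cdot\na\phi . \]
The Green's function of $-\Delta$ in $\HH$ and the Poisson kernel with pole at the origin are
\[ G(\zeta,\zeta')=\frac1{4\pi}\ln\Bigl(1+\frac{4\eta\eta'}{|\zeta-\zeta'|^2}\Bigr),\qquad P(\zeta)=\frac{\eta}{\pi\rho^2}. \]
For a nonnegative measure $\mu$ on $\HH$, we set $G\mu:=\int G(\cdot,\zeta')\,d\mu(\zeta')$ and
\[ Q[\mu]:=\int P\,d\mu,\qquad I[\mu]:=\int\eta\,d\mu,\qquad E[\mu]:=\iint G\,d\mu\,d\mu . \]
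We will use the following classical fact \cite{landkof}. If $E[\mu]<\infty$, then $G\mu$ belongs to the closure of $C_c^\infty(\HH)$ for the Dirichlet norm, $-\Delta G\mu=\mu$, and $\|\na G\mu\|_{L^2}^2=E[\mu]$.

We correct the kernel by a multiple of the stream function $\eta$ of $H$:
\[ \tilde G(\zeta,\zeta'):=G(\zeta,\zeta')-\eta P(\zeta'). \]
When $Q[\mu]<\infty$, the corresponding stream function and velocity are
\begin{equation}\label{biot}
\psi_\mu:=\int\tilde G(\cdot,\zeta')\,d\mu(\zeta')=G\mu-Q[\mu]\eta,\qquad V_\mu:=-\na_x^\perp\psi_\mu=Q[\mu]H-\na_x^\perp G\mu .
\end{equation}
Hence $\curl V_\mu=\mu$, and $V_\mu$ satisfies the Kutta condition with the amplitude $Q[\mu]$. Computing $\pd_\zeta\tilde G$, we find
\begin{equation}\label{gradG}
|\na_\zeta\tilde G(\zeta,\zeta')|=P(\zeta')\,\Bigl|\frac{|\zeta'|^2}{(\zeta-\zeta')(\zeta-\bar\zeta')}-1\Bigr| .
\end{equation}

The next observation will dictate the shape of the source of vorticity.

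\begin{lemma}\label{circle}
For all $\rho>0$ and $\zeta'\in\HH$, we have $\int_0^\pi\tilde G(\rho e^{i\vt},\zeta')\sin\vt\,d\vt\le0$.
\end{lemma}

\begin{proof}
With $q=\min(\rho/\rho',\rho'/\rho)$, we have $G=\frac1\pi\sum_{n\ge1}\frac{q^n}n\sin n\vt\,\sin n\vt'$. The integral is therefore equal to $\frac12(q-\rho/\rho')\sin\vt'$.
\end{proof}

\subsection{The symmetrized kernel}\

We write a vector field on $\HH$ in the form $X=A+i\eta k$, with $A$ and $k$ real. Given two distinct points $\zeta_1,\zeta_2$, we use the notations $f_i=f(\zeta_i)$ and $[f]=f_1-f_2$, and we put $b:=\eta^2$. We define the symmetric kernel $M_X$ by
\[ X_1\cdot\na_{\zeta_1}\tilde G(\zeta_1,\zeta_2)+X_2\cdot\na_{\zeta_2}\tilde G(\zeta_2,\zeta_1)=\pi P_1P_2\,M_X(\zeta_1,\zeta_2). \]
It is linear in $X$. For a test function $\phi$, we set $X_\phi:=j^{-1}\na^\perp\phi$ and $M_\phi:=M_{X_\phi}$. Then $V_\mu\cdot\na_x\phi=X_\phi\cdot\na\psi_\mu$. Assume that $\mu=jw\,d\zeta$, where $w\ge 0$ is bounded with bounded support, and that $\na\phi$ is bounded on this support. Fubini's theorem gives
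\begin{equation}\label{sym}
\int V_\mu\cdot\na_x\phi\,d\mu=\frac\pi2\iint M_\phi\,dp\,dp,\qquad\text{where } p:=P\mu .
\end{equation}

\begin{lemma}
We have
\begin{equation}\label{M}
M_X=s_1s_2\,\frac ND-s_1k_1-s_2k_2,
\end{equation}
where
\begin{align}
N&:=|[\zeta]|^2\Bigl(k_1+k_2-2\re\frac{[X]}{[\zeta]}\Bigr)=(k_1+k_2)[\xi]^2-2[A][\xi]-[b][k],\label{N}\\
D&:=|\zeta_1-\zeta_2|^2|\zeta_1-\bar\zeta_2|^2\ \ge\ [b]^2 .\notag
\end{align}
\end{lemma}

\begin{proof}
Let the two points move with the velocity $X$. The logarithmic derivative of $\eta_1\eta_2/|[\zeta]|^2$ is $N/|[\zeta]|^2$. Since $|[\zeta]|^2+4\eta_1\eta_2=|\zeta_1-\bar\zeta_2|^2$, the derivative of $G(\zeta_1,\zeta_2)$ is $\eta_1\eta_2N/(\pi D)$. The correction contributes $-\eta_1k_1P_2-\eta_2k_2P_1$, which gives \eqref{M}. The second form of $N$ comes from $2[\eta k][\eta]=(k_1+k_2)[\eta]^2+[b][k]$. Finally, $D\ge[\eta]^2(\eta_1+\eta_2)^2=[b]^2$.
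\end{proof}

We read on \eqref{M} the scaling rule
\begin{equation}\label{scaling}
M_X(\ell\zeta_1,\ell\zeta_2)=M_{X^\ell}(\zeta_1,\zeta_2),\qquad X^\ell(\zeta):=\ell X(\ell\zeta),\quad \ell>0 .
\end{equation}
In particular, $M_X$ is homogeneous of degree $d+1$ if $X$ is homogeneous of degree $d$. It is thus enough to study pairs with $\rho_1\le\rho_2=1$.

\begin{lemma}\label{crude}
Let $\rho_1\le\rho_2=1$ and $\mathcal A:=\{\zeta\in\HH:\frac12\le\rho\le1\}$.
\begin{itemize}
\item[(i)] If $\rho_1\le\frac12$, then $|M_X|\le C\bigl(\rho_1^2|A_1|+\rho_1^3|k_1|+|A_2|+|k_2|\bigr)$.
\item[(ii)] If $\rho_1\ge\frac12$, then $|M_X|\le C\|(A,k)\|_{W^{1,\infty}(\mathcal A)}\,|\zeta_1-\bar\zeta_2|^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
In the first case, $D\ge1/16$, $D=1+O(\rho_1)$ and $[\xi]^2-[b]=1+O(\rho_1)$. The coefficient of $k_1$ in \eqref{M} is therefore
\[ s_1\Bigl(\frac{[\xi]^2-[b]}D-1\Bigr)=O(\rho_1^3). \]
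The coefficient of $A_1$ is $O(s_1)$, and the two others are bounded. In the second case, \eqref{N} gives $|N|\le C\|(A,k)\|_{W^{1,\infty}(\mathcal A)}|[\zeta]|^2$, and $|\zeta_1-\bar\zeta_2|\le2$.
\end{proof}

This lemma leaves aside the pairs of points which are close to each other and to the boundary. For them we need some structure on $X$. A first example is the distance to the boundary,
\[ \phi_1(re^{i\theta}):=\dist(re^{i\theta},\pd\Pi)=r\sin\bigl(\min(\theta,\tfrac\pi2,\alpha\pi-\theta)\bigr). \]
In the variable $\zeta$, this function is homogeneous of degree $\alpha$, of class $C^{1,1}$ away from the origin, and comparable to $\rho^{\alpha-1}\eta$.

\begin{lemma}\label{bounded}
\begin{itemize}
\item[(a)] If $\phi\in C_c^\infty(\HH)$, then $M_\phi$ is bounded, and continuous outside the diagonal.
\item[(b)] We have $|M_{\phi_1}|\le C\max(\rho_1,\rho_2)^{2-\alpha}$.
\end{itemize}
\end{lemma}

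\begin{proof}
(a) Let $\rho_1\le\rho_2$. If $\rho_1\le\rho_2/2$, then \eqref{scaling} and Lemma \ref{crude} (i) give $|M_\phi|\le C\sup(\rho|A|+\rho^2|k|)$. In the other case, $M_\phi=0$ unless one of the points lies in the support of $\phi$. Then $\rho_2$ stays in a compact subset of $(0,\infty)$ and $|\zeta_1-\bar\zeta_2|\ge\eta_1+\eta_2$ is bounded from below, so Lemma \ref{crude} (ii) applies. The continuity is clear.

(b) The field $X=X_{\phi_1}$ is homogeneous of degree $1-\alpha$, so we assume that $\rho_1\le\rho_2=1$. For $\vt<\pi/(2\alpha)$ we have $\phi_1=\im\zeta^\alpha$, hence $X=-\alpha^{-1}\zeta^{1-\alpha}$. The situation is symmetric near the negative axis. Thus $X$ extends holomorphically to the disks $B(\pm1,\frac12)$, with $X(\bar\zeta)=\overline{X(\zeta)}$. In particular $(A,k)\in W^{1,\infty}(\mathcal A)$, and Lemma \ref{crude} bounds $M_X$ unless $|\zeta_1-\bar\zeta_2|<1/10$.

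In this last case, the points $\zeta_1,\zeta_2,\bar\zeta_1,\bar\zeta_2$ belong to one of the disks $B(\pm1,\frac14)$. We have $k_i=(X(\zeta_i)-X(\bar\zeta_i))/(\zeta_i-\bar\zeta_i)$. Applying the Cauchy formula on the circle $\pd B(\pm1,\frac13)$ to each difference quotient, we get
\begin{align*}
k_1+k_2-2\re\frac{[X]}{[\zeta]}&=\frac1{2\pi i}\oint X(z)\Bigl(\frac1{z-\zeta_1}-\frac1{z-\bar\zeta_2}\Bigr)\Bigl(\frac1{z-\bar\zeta_1}-\frac1{z-\zeta_2}\Bigr)dz\\
&=O(|\zeta_1-\bar\zeta_2|^2).
\end{align*}
Hence $N/D$ is bounded, and so is $M_X$.
\end{proof}

\subsection{A test function with a negative kernel}\

For $\tau\in[0,1]$, let $Z_\tau$ be the vector field given by
\[ A=-\frac\xi s\Bigl(1-\tau\frac{\eta^2}s\Bigr),\qquad k=\frac1s\Bigl(1-\tau\frac{\xi^2}s\Bigr). \]
It is homogeneous of degree $-1$, and a direct computation shows that
\begin{equation}\label{Zgrad}
\na^\perp\bigl(\xi\eta\,s^{-\gamma}\bigr)=s^{1-\gamma}Z_{2\gamma}.
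\end{equation}

\begin{lemma}\label{exact}
With $c_i:=\cos\vt_i$, we have
\[ M_{Z_\tau}=-1+\tau(c_1^2+c_2^2)-\tau\,\frac{(s_1+s_2)(c_1\rho_2-c_2\rho_1)^2}{D}\ \le\ -1+2\tau . \]
\end{lemma}

\begin{proof}
We write $Z_\tau=Z_0+\tau W$. For $Z_0=-1/\zeta$, we have $k=1/s$ and $[Z_0]/[\zeta]=1/(\zeta_1\zeta_2)$. Hence $N=|[\zeta]|^2\,|1/\zeta_1-1/\bar\zeta_2|^2=D/(s_1s_2)$, and $M_{Z_0}=1-1-1=-1$.

For $W$, we put $a:=\xi^2$. Then $k=-a/s^2$ and $A=-\xi l$, with $l:=-b/s^2$. Since $k+l=-1/s$ and $2[\xi l][\xi]=(l_1+l_2)[\xi]^2+[a][l]$, formula \eqref{N} becomes
\begin{align*}
N&=-\Bigl(\frac1{s_1}+\frac1{s_2}\Bigr)[\xi]^2+[a][l]-[b][k]\\
&=-\Bigl(\frac1{s_1}+\frac1{s_2}\Bigr)[\xi]^2-(a_1b_2-a_2b_1)\Bigl(\frac1{s_1^2}-\frac1{s_2^2}\Bigr).
\end{align*}
Now $a_1b_2-a_2b_1=s_1s_2(c_1^2-c_2^2)$ and $[\xi]=c_1\rho_1-c_2\rho_2$. Therefore
\[ s_1s_2N=-(s_1+s_2)\bigl([\xi]^2+(c_1^2-c_2^2)(s_2-s_1)\bigr)=-(s_1+s_2)(c_1\rho_2-c_2\rho_1)^2 . \]
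As $-s_ik_i=c_i^2$, the result follows from \eqref{M}.
\end{proof}

\begin{remark}
For the plate, $\alpha=2$, the field $Z_0$ is associated with the test function $x_2$, and the identity $M_{Z_0}=-1$ is the classical balance between the impulse of the vorticity and the suction at the edge (see \cite{saffman} for these notions). It does not exclude a concentration of $P\mu$ at the origin by itself, because it carries no singular weight. We now insert such a weight.
\end{remark}

\begin{proposition}\label{sign}
There exist $\delta\in(0,\frac14)$ and $c>0$, depending only on $\alpha$, such that $\gamma:=2-\alpha+\delta<\frac14$ and such that the function $\phi_2:=\xi\eta\,s^{-\gamma}$ satisfies
\[ M_{\phi_2}(\zeta_1,\zeta_2)\le-c\,\max(\rho_1,\rho_2)^{-2\delta}\qquad\text{for all }\zeta_1\ne\zeta_2\text{ in }\HH . \]
\end{proposition}

\begin{proof}
Let $0<\delta<1/4$, so that $2\gamma\in[0,1]$. By \eqref{Zgrad}, we have $\alpha^2X_{\phi_2}=s^{-\delta}Z_{2\gamma}$. By homogeneity we assume that $\rho_1\le\rho_2=1$, and we decompose
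\[ \alpha^2X_{\phi_2}=Z_{2\gamma}+Y,\qquad Y:=(s^{-\delta}-1)Z_{2\gamma}. \]
We claim that $M_Y\le C\delta$, with an absolute constant $C$. Given this claim, Lemma \ref{exact} yields
\[ \alpha^2M_{\phi_2}\le-1+4\gamma+C\delta=-(4\alpha-7)+(4+C)\delta, \]
and it suffices to take $\delta$ small enough.

Let $A$ and $k$ now denote the components of $Y$. They vanish at $\zeta_2$. If $\rho_1\le1/2$, Lemma \ref{crude} (i) gives
\[ |M_Y|\le C\rho_1(\rho_1^{-2\delta}-1)\le C\delta . \]
Next, $\|(A,k)\|_{W^{1,\infty}(\mathcal A)}\le C\delta$. So Lemma \ref{crude} (ii) proves the claim when $\rho_1\ge 1/2$ and $|\zeta_1-\bar\zeta_2|\ge c_0$, where $c_0$ is a small absolute constant to be chosen.

It remains to treat the case $|\zeta_1-\bar\zeta_2|<c_0$. In the variables $(\xi,b)$, both points are then at distance at most $3c_0$ from the same point $(\pm1,0)$. Near this point, $A$ and $k$ are smooth functions of $(\xi,b)$, with $C^2$ norms bounded by $C\delta$. At the point itself,
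\[ k=0,\qquad\pd_\xi A=2\delta . \]
By the mean value theorem,
\[ k_i=O(c_0\delta),\qquad [A]=\bigl(2\delta+O(c_0\delta)\bigr)[\xi]+O(\delta)[b],\qquad |[k]|\le C\delta\bigl(|[\xi]|+|[b]|\bigr). \]
We insert this in \eqref{N} and we fix $c_0$ small enough. We obtain
\[ N\le-2\delta[\xi]^2+C\delta\bigl(|[\xi]|\,|[b]|+[b]^2\bigr)\le C\delta[b]^2\le C\delta D . \]
By \eqref{M}, this proves the claim.
\end{proof}

The numbers $\delta$ and $\gamma$ are fixed for the rest of the paper.

\section{{\it A priori} estimates}\label{sect3}

\subsection{The approximate profiles}\

For a self-similar flow, the vorticity equation reads $\diver_x\bigl((V-\beta x)\Omega\bigr)+\lambda\Omega=0$, where $\Omega=\curl V$. We add a viscosity and a source close to the edge, and we truncate the domain. Let $h\in C_c^\infty((1,2))$ be a fixed nonnegative function, not identically zero. For $0<\nu\le\e\le1/2$, we set
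\[ \OO_\e:=\{\zeta\in\HH:\rho<1/\e\},\qquad f_\e(\zeta):=\e^{-3}\eta\,h(\rho/\e). \]
The integral of $f_\e$ does not depend on $\e$. We look for a number $\sigma>0$ and a nonnegative function $w\in H^2\cap H^1_0(\OO_\e)$, extended by zero, such that
\begin{equation}\label{approx}
-\nu\Delta w-\diver\Bigl(w\,\bigl(\na^\perp\psi_\mu+\tfrac\beta\alpha j\zeta\bigr)\Bigr)+\lambda jw=\sigma f_\e\quad\text{in }\OO_\e,\qquad\mu:=jw\,d\zeta .
\end{equation}
The intensity $\sigma$ will be adjusted so that $Q[\mu]=1$.

For such a solution we put $p:=P\mu$. We denote by $J$ the measure with density $-\nu\pd_nw$ on the half-circle $\{\rho=1/\e\}$, where $n$ is the outer normal. It is nonnegative because $w\ge0$. Let $\phi\in H^2\cap W^{1,\infty}(\OO_\e)$ vanish on the real axis. Green's formula and \eqref{sym} give
\begin{multline}\label{tested}
\int\Bigl(\lambda\phi+\frac\beta\alpha\zeta\cdot\na\phi\Bigr)d\mu+\int\phi\,dJ-\nu\int w\,\Delta\phi\,d\zeta\\
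=\frac\pi2\iint M_\phi\,dp\,dp+\sigma\int\phi f_\e\,d\zeta .
\end{multline}
The functions $\phi_1$, $\phi_2$ and $\psi_\mu$ are admissible in this identity.

\begin{lemma}\label{sigma}
There exists $C_0$, independent of $\e$ and $\nu$, such that every solution of \eqref{approx} with $Q[\mu]\le1$ satisfies $\sigma\le C_0\,\e^{2-2\alpha}$.
\end{lemma}

\begin{proof}
We fix $\phi_*\in C_c^\infty(\HH\cap\{1<\rho<2\})$ with $\int\phi_*\,\eta\,h(\rho)\,d\zeta=1$, and we take $\phi=\e^{2\alpha-2}\phi_*(\zeta/\e)$ in \eqref{tested}. The source term equals $\sigma\e^{2\alpha-2}$ and the boundary term vanishes. By \eqref{scaling} and Lemma \ref{bounded} (a), $M_\phi$ is bounded independently of $\e$. On the support $K$ of $\phi$, we have $P\ge1/(C\e)$ and $j\ge\e^{2\alpha-2}$. Hence $\mu(K)\le C\e$ and $\int_Kw\,d\zeta\le C\e^{3-2\alpha}$. Therefore
\[ \sigma\e^{2\alpha-2}\le C\bigl(1+\e^{2\alpha-1}+\nu\e^{-1}\bigr)\le C_0 .\qedhere \]
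\end{proof}

\begin{proposition}\label{exist}
For all $0<\nu\le\e\le1/2$, there exists a solution $(\sigma,w)$ of \eqref{approx} such that
\[ Q[\mu]=1,\qquad \|w\|_{L^3(\Pi,dx)}\le C_\e\,\nu^{-2/3}, \]
where $C_\e$ does not depend on $\nu$.
\end{proposition}

\begin{proof}
Let $v\in L^4(\OO_\e)$ be nonnegative, and let $\psi$ be the stream function \eqref{biot} of the measure $jv\,d\zeta$. As $Pj$ is bounded on $\OO_\e$ and $|\na_\zeta G|\le C|\zeta-\zeta'|^{-1}$, the field $\na\psi\in L^\infty(\OO_\e)$ depends continuously on $v$. The field $B:=-\na^\perp\psi-\frac\beta\alpha j\zeta$ is bounded, and $\diver B=-2\beta j$. By Lemma A in the Annexe, there is a unique $z\in H^1_0(\OO_\e)$ such that
\[ -\nu\Delta z+\diver(zB)+\lambda jz=f_\e . \]
It is nonnegative, it belongs to $H^2$, and it is bounded in $H^1_0$ independently of $v$. Since $z\ne0$, we have $Q[jz\,d\zeta]>0$. We set $\Sigma:=2C_0\e^{2-2\alpha}$ and
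\[ \mathcal T(v):=\sigma z,\qquad\sigma:=\min\bigl(\Sigma,\ 1/Q[jz\,d\zeta]\bigr). \]
The range of $\mathcal T$ is bounded in $H^1_0$, hence relatively compact in $L^4$. The map $\mathcal T$ is continuous for the $L^4$ norm, by this compactness and the uniqueness of $z$. Schauder's theorem, applied to the nonnegative functions of a large ball of $L^4$, gives a fixed point $w$.

This function solves \eqref{approx}, with $Q[\mu]\le1$. Lemma \ref{sigma} shows that $\sigma<\Sigma$, which forces $Q[\mu]=1$. The $L^3$ bound follows from Lemma A and from $\sigma\le\Sigma$.
\end{proof}

In the variable $x$, the functions $\phi_1$ and $\phi_2$ are homogeneous of degrees $1$ and $(2-2\gamma)/\alpha>3/4$. Hence $\Delta_x\phi_1$ and $\Delta_x\phi_2$ belong to $L^{3/2}(dx)$ on bounded subsets of $\Pi$. By H\"older's inequality,
\[ \nu\int w\,|\Delta\phi_i|\,d\zeta=\nu\int w\,|\Delta_x\phi_i|\,dx\le C_\e\,\nu^{1/3},\qquad i=1,2 . \]
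For each $\e$, we choose $\nu=\nu_\e\le\e$ so small that
\begin{equation}\label{visc}
\nu\int w\,\bigl(|\Delta\phi_1|+|\Delta\phi_2|\bigr)\,d\zeta\le1 .
\end{equation}
We denote by $\mu_\e$, $p_\e$, $J_\e$, $\sigma_\e$ the corresponding objects. Each $p_\e$ is a probability measure, and all the constants below are independent of $\e$.

\subsection{Vorticity estimates}\

We first control the vorticity far from the edge.

\begin{lemma}\label{far}
We have $\displaystyle\int\rho^{\alpha+1}\,dp_\e+\int\rho^{\alpha-1}\eta\,dJ_\e\le C$.
\end{lemma}

\begin{proof}
We take $\phi=\phi_1$ in \eqref{tested}. The first term is $(\lambda+\beta)\int\phi_1\,d\mu_\e$, which is comparable to $\int\rho^{\alpha+1}dp_\e$. By Lemma \ref{sigma}, the source term is at most $C\sigma_\e\e^\alpha\le C\e^{2-\alpha}\le C$. With \eqref{visc} and Lemma \ref{bounded} (b), we get
\[ \int\rho^{\alpha+1}\,dp_\e+\int\rho^{\alpha-1}\eta\,dJ_\e\le C+C\int\rho^{2-\alpha}\,dp_\e . \]
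Since $0\le2-\alpha<\alpha+1$, Young's inequality absorbs the last integral.
\end{proof}

The following estimate is the one which preserves the Kutta condition in the limit.

\begin{proposition}\label{edge}
For all $R>0$, we have $p_\e(\{\rho<R\})\le CR^\delta$.
\end{proposition}

\begin{proof}
We take $\phi=\phi_2$ in \eqref{tested}. The source term vanishes, because $\phi_2$ is odd in $\xi$ and $f_\e$ is even. The function $\phi_2$ is homogeneous and $|\phi_2|\le\rho^{1-2\gamma}\eta$. Moreover,
\[ 0<1-2\gamma=2\alpha-3-2\delta\le\alpha-1 . \]
Therefore, by Lemma \ref{far},
\[ \int|\phi_2|\,d\mu_\e+\int|\phi_2|\,dJ_\e\le\pi\int(1+\rho^{\alpha+1})\,dp_\e+\int\rho^{\alpha-1}\eta\,dJ_\e\le C . \]
Together with \eqref{visc}, this bounds the left hand side of \eqref{tested}. Proposition \ref{sign} then gives
\[ R^{-2\delta}p_\e(\{\rho<R\})^2\le\iint\max(\rho_1,\rho_2)^{-2\delta}\,dp_\e\,dp_\e\le C .\qedhere \]
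\end{proof}

\subsection{Velocity estimate}\

Our bound on $\sigma_\e$ is not uniform, so the source might supply an unbounded energy. Lemma \ref{circle} shows that it supplies none.

\begin{proposition}\label{energy}
We have
\[ \lambda E[\mu_\e]\le\Bigl(\lambda+\frac\beta\alpha\Bigr)I[\mu_\e]+C\e^{\alpha-1}\le C . \]
\end{proposition}

\begin{proof}
We take $\phi=\psi:=\psi_{\mu_\e}=G\mu_\e-\eta$ in \eqref{tested}. The nonlinear term vanishes by \eqref{sym}, since $V_{\mu_\e}\cdot\na_x\psi=0$. The viscous term is $-\nu\int w\Delta\psi=\nu\int jw^2\ge0$. Integrating Lemma \ref{circle} against $\mu_\e$, and then in $\rho$, we find that $\int\psi f_\e\le0$. By Lemma \ref{far},
\[ \int\psi\,dJ_\e\ge-\int\eta\,dJ_\e\ge-C\e^{\alpha-1}. \]
Finally, $G$ is symmetric and invariant under dilations, so $\int\zeta\cdot\na G\mu_\e\,d\mu_\e=0$. Hence
\[ \int\Bigl(\lambda\psi+\frac\beta\alpha\zeta\cdot\na\psi\Bigr)d\mu_\e=\lambda E[\mu_\e]-\Bigl(\lambda+\frac\beta\alpha\Bigr)I[\mu_\e]. \]
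This proves the first inequality. The second one follows from Lemma \ref{far}, because $I[\mu_\e]=\pi\int\rho^2dp_\e$ and $2<\alpha+1$.
\end{proof}

\section{Passing to the limit}\label{sect4}

\subsection{Compactness for the vorticity}\

\begin{proposition}\label{limit}
There exist a sequence $\e\to0$ and a nonnegative Radon measure $\mu$ on $\HH$, without atoms, such that $p_\e\to p:=P\mu$ against bounded continuous functions on $\HH$. This measure satisfies
\begin{gather}
Q[\mu]=1,\qquad\int\rho^{\alpha+1}dp\le C,\qquad p(\{\rho<R\})\le CR^\delta\quad\text{for all }R>0,\label{lim1}\\
\lambda E[\mu]\le\Bigl(\lambda+\frac\beta\alpha\Bigr)I[\mu]<\infty .\label{lim2}
\end{gather}
\end{proposition}

\begin{proof}
Let us check that the family $(p_\e)$ is tight in the \emph{open} half-plane. By Lemma \ref{far} and Proposition \ref{edge}, the mass of $p_\e$ outside $\{1/R\le\rho\le R\}$ tends to zero as $R\to\infty$, uniformly in $\e$. It remains to control the mass near the real axis. Let $\chi_0$ be a smooth function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $0<\ell<1<R$, we set $\chi:=\eta\,\chi_0(\eta/\ell)\,\chi_0(\xi/R)$. By Proposition \ref{energy},
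\[ \int\chi\,d\mu_\e=\int_\HH\na\chi\cdot\na G\mu_\e\,d\zeta\le C\|\na\chi\|_{L^2(\HH)}\le C(\ell R)^{1/2}. \]
Hence $p_\e(\{\eta<\ell,\ 1/R\le\rho\le R\})\le CR^{5/2}\ell^{1/2}$, and the tightness follows.

By Prokhorov's theorem, a subsequence converges to a probability measure $p$ on $\HH$, and we define $\mu:=p/P$. The bounds \eqref{lim1} follow by lower semicontinuity. Since $\alpha+1>2$, Lemma \ref{far} also gives $I[\mu_\e]\to I[\mu]$. The kernel $G/(P_1P_2)$ is nonnegative and lower semicontinuous, so $E[\mu]\le\liminf E[\mu_\e]$. Then Proposition \ref{energy} gives \eqref{lim2}. As $G$ is infinite on the diagonal, $\mu$ has no atoms.
\end{proof}

We define the profile by $V:=V_\mu$. The Dirichlet integral is conformally invariant, so \eqref{biot} gives
\begin{equation}\label{VH}
V-H\in L^2_\sigma(\Pi),\qquad\|V-H\|_{L^2(\Pi)}^2=E[\mu],\qquad\curl V=\mu .
\end{equation}

\subsection{The equation for the profile}\

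\begin{proposition}\label{profile}
For every $\phi\in C_c^\infty(\Pi)$, we have
\[ \int_\Pi(\lambda\phi+\beta x\cdot\na_x\phi)\,d\mu+\int_\Pi V\otimes V:\na_x\na_x^\perp\phi\,dx=0 . \]
\end{proposition}

\begin{proof}
The measure $p\otimes p$ does not charge the diagonal, because $p$ has no atoms. By Lemma \ref{bounded} (a), we therefore have
\begin{equation}\label{cont}
\iint M_\phi\,dq_n\,dq_n\to\iint M_\phi\,dp\,dp
\end{equation}
for any sequence of nonnegative absolutely continuous measures $q_n$ which converges to $p$ against bounded continuous functions.

We apply this to $p_\e$ in \eqref{tested}. For small $\e$, the source term and the boundary term vanish. The viscous term is bounded by $C_\phi\nu_\e$, since $Pj$ is bounded from below on the support of $\phi$. We obtain
\begin{equation}\label{vort}
\int(\lambda\phi+\beta x\cdot\na_x\phi)\,d\mu=\frac\pi2\iint M_\phi\,dp\,dp .
\end{equation}

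To identify the right hand side, we restrict $\mu$ to an increasing sequence of compact sets which exhausts $\HH$, and then we mollify. The energy of the discarded part tends to zero by dominated convergence. After odd extension, a radial mollification commutes with $G$. We thus find smooth nonnegative measures $\mu_n$, with compact support in $\HH$, such that $P\mu_n\to p$ against bounded continuous functions and $\na G\mu_n\to\na G\mu$ in $L^2(\HH)$. In particular $Q[\mu_n]\to1$, and $V_{\mu_n}\to V$ in $L^2_{\loc}(\Pi)$. An integration by parts and \eqref{sym} give
\[ \int_\Pi V_{\mu_n}\otimes V_{\mu_n}:\na_x\na_x^\perp\phi\,dx=-\int V_{\mu_n}\cdot\na_x\phi\,d\mu_n=-\frac\pi2\iint M_\phi\,d(P\mu_n)\,d(P\mu_n). \]
We let $n\to\infty$, using \eqref{cont}, and we compare with \eqref{vort}.
\end{proof}

\subsection{The velocity near the edge}\

\begin{proposition}\label{velocity}
With $\kappa:=\delta/4$, we have for all $r>0$
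\[ \frac1{r^2}\int_{\Pi\cap B(0,r)}|V|\,dx\le Cr^{\frac1\alpha-1+\kappa}. \]
\end{proposition}

\begin{proof}
For $r\ge2^{-\alpha}$, this follows from \eqref{VH}. Let now $R:=r^{1/\alpha}\le1/2$. As $|V|\,dx=j^{1/2}|\na\psi_\mu|\,d\zeta$, the left hand side is at most $\alpha R^{-\alpha-1}\int_{\rho<R}|\na\psi_\mu|\,d\zeta$. Since $\delta/\alpha>\kappa$, it is enough to prove that
\begin{equation}\label{goal}
\int_{\rho<R}|\na\psi_\mu|\,d\zeta\le CR^{2+\delta}\ln(1/R).
\end{equation}
The strip $\{\rho<R,\ \eta<R^5\}$ has area at most $2R^6$. By the Cauchy-Schwarz inequality and \eqref{lim2}, it contributes at most $CR^3$.

On the remaining set $S:=\{\rho<R,\ \eta\ge R^5\}$, we use \eqref{gradG}. If $\rho'\ge2R$, then $|\na_\zeta\tilde G|\le CP(\zeta')R/\rho'$ on $S$. By \eqref{lim1},
\[ \int_{\rho'\ge2R}\frac R{\rho'}\,dp\le\sum_{n\ge1}2^{-n}p(\{\rho'<2^{n+1}R\})\le CR^\delta, \]
so these points contribute at most $CR^{2+\delta}$. If $\rho'<2R$, we note that $|\zeta-\bar\zeta'|\ge\max(R^5,|\zeta-\zeta'|)$ on $S$. Hence
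\[ \int_S|\na_\zeta\tilde G|\,d\zeta\le CP(\zeta')R^2\Bigl(1+\int_0^{3R}\frac{d\ell}{\max(R^5,\ell)}\Bigr)\le CP(\zeta')R^2\ln(1/R). \]
Integrating against $\mu$ and using \eqref{lim1} once more, we obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We set $u(t,x):=t^{\beta-1}V(x/t^\beta)$. Its vorticity $\omega(t)$ is $t^\lambda$ times the image of $\mu$ under $x\mapsto t^\beta x$. We have $t^{\beta-1}H(x/t^\beta)=t^mH(x)$. By \eqref{VH}, it follows that $u(t)-t^mH\in L^2_\sigma(\Pi)$ and
\begin{equation}\label{norm}
\|u(t)-t^mH\|_{L^2(\Pi)}^2=t^{2\lambda}E[\mu],
\end{equation}
which tends to zero with $t$.

Let $\phi\in C_c^\infty((0,\infty)\times\Pi)$, and write $\phi(t,x)=\tilde\phi(t,y)$ with $y=x/t^\beta$. We have $\int u\cdot\pd_t\na^\perp\phi\,dx=-\int\pd_t\phi\,d\omega(t)$. After a change of variables and an integration by parts in time, the left hand side of \eqref{weak} becomes
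\[ \int_0^\infty t^{\lambda-1}\Bigl(\int_\Pi(\lambda\tilde\phi+\beta y\cdot\na_y\tilde\phi)\,d\mu+\int_\Pi V\otimes V:\na_y\na_y^\perp\tilde\phi\,dy\Bigr)dt . \]
It vanishes by Proposition \ref{profile}. So $u$ is a weak solution in the sense of Definition \ref{def}.

Point (a) follows from Proposition \ref{limit}, because $\phi_1\,d\mu$ is comparable to $\rho^{\alpha+1}dp$. For (b), the left hand side of \eqref{kutta} equals $t^{\lambda-\beta/\alpha}Q[\mu]=t^m$, and the velocity bound is Proposition \ref{velocity} after rescaling. Finally, $I(t)=t^{\lambda+\beta/\alpha}I[\mu]$. In view of \eqref{norm}, the inequality in (c) is \eqref{lim2} multiplied by $t^{2\lambda-1}$.
\end{proof}

\section*{Annexe}

\subsection*{The linear problem}\

We prove here the statement used in Proposition \ref{exist}. The bounds do not depend on the size of the drift.

\begin{linlemma}
Let $0<\nu\le\e\le1/2$, and let $B\in L^\infty(\OO_\e)$ satisfy $\diver B=-2\beta j$. Then the problem
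\[ Lz:=-\nu\Delta z+\diver(zB)+\lambda jz=f_\e,\qquad z\in H^1_0(\OO_\e), \]
has a unique solution. It is nonnegative, it belongs to $H^2(\OO_\e)$, and
\[ \|\na z\|_{L^2(\OO_\e)}\le C_\e\,\nu^{-1},\qquad\|z\|_{L^3(\Pi,dx)}\le C_\e\,\nu^{-2/3}, \]
where $C_\e$ is independent of $B$ and $\nu$.
\end{linlemma}

\begin{proof}
Let $z\in H^1_0$ satisfy $Lz=g\in L^2$. We multiply by $\min(z_+/\ell,1)$ and we let $\ell\to0$. The diffusion term is nonnegative. The drift term is bounded by $\|B\|_{L^\infty}\int_{\{0<z<\ell\}}|\na z|$, which tends to zero. Hence
\[ \lambda\int jz_+\,d\zeta\le\int g_+\,d\zeta . \]
Applied to $z$ and $-z$, this shows that $L$ is injective, and that $z\ge0$ when $g\ge0$. The Fredholm alternative then gives the existence and the uniqueness. Since $\Delta z\in L^2$ and $\OO_\e$ is convex, we have $z\in H^2$ by \cite[Theorem 3.2.1.2]{grisvard}.

For $g=f_\e$, the inequality above says that $\|z\|_{L^1(\Pi,dx)}\le C$. We now multiply the equation by $z$. As $\lambda-\beta>-1$, we get
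\[ \nu\|\na z\|_{L^2}^2\le\int jz^2\,d\zeta+\int f_\e z\,d\zeta . \]
Seen as a function of $x$ and extended by zero, $z$ belongs to $H^1(\R^2)$ and has the same Dirichlet integral. The Gagliardo-Nirenberg inequality
\[ \|z\|_{L^q(dx)}\le C\|z\|_{L^1(dx)}^{1/q}\|\na z\|_{L^2}^{1-1/q},\qquad q=2,3, \]
used with $q=2$, gives $\int jz^2\,d\zeta\le C\|\na z\|_{L^2}$. Poincar\'e's inequality gives $\int f_\e z\,d\zeta\le C_\e\|\na z\|_{L^2}$. This proves the first bound, and the case $q=3$ gives the second one.
\end{proof}

\section*{List of notations}

\subsection*{Domains and parameters:}\

$\Pi$ is the fluid domain, of opening $\alpha\pi$, and $\HH=T(\Pi)$ is the upper half-plane.

$\zeta=\xi+i\eta=\rho e^{i\vt}$, $s=\rho^2$, $b=\eta^2$, and $j$ is the Jacobian of $T^{-1}$.

$\OO_\e$ is the half-disk of radius $1/\e$.

$\beta$ is the similarity exponent and $\lambda=2\beta-1$.

$\delta$ and $\gamma$ are given by Proposition \ref{sign}.

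\subsection*{Functions:}\

$H$ is the potential flow, $G$ the Green's function and $P$ the Poisson kernel.

$\tilde G$, $\psi_\mu$ and $V_\mu$ are the corrected kernel, the stream function and the velocity, see \eqref{biot}.

$Q[\mu]$, $I[\mu]$ and $E[\mu]$ are the amplitude, the impulse and the energy, and $p=P\mu$.

$M_\phi$ is the symmetrized kernel, see \eqref{sym} and \eqref{M}.

$\phi_1$ is the distance to the boundary and $\phi_2=\xi\eta\,s^{-\gamma}$.

$\sigma_\e f_\e$ is the source of vorticity and $J_\e$ the flux through the outer boundary.

\end{document}
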